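\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ve}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\CD}{\mathrm{CD}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Lip}{Lip}

\title{Markov type and Lipschitz extension\\ under nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
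We prove that complete $N$-dimensional Riemannian manifolds of nonnegative Ricci curvature,
and all $\RCD(0,N)$ spaces, have Markov type $2$ with constant $O(N^{1/4})$, and that this order is optimal.
Consequently, a Lipschitz map from a subset of such a space into a Hilbert space, or into a fixed
$2$-uniformly convex Banach space, extends with a loss of $O(N^{1/4})$ in the Lipschitz constant.
The exponent $1/4$ is optimal here too, already for Euclidean targets.
\end{abstract}

\section{Introduction}\label{sc:int}

This article determines how far the Hilbertian behaviour of nonnegatively curved spaces persists
when the bound on the sectional curvature is weakened to a bound on the Ricci curvature.
We measure this behaviour by Markov type and by the extension of Lipschitz maps.

Kirszbraun's theorem extends a Lipschitz map between Hilbert spaces from any subset without increasing its Lipschitz constant.
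Ball \cite{Ba} introduced Markov type in order to prove extension theorems in which a bounded loss is allowed.
Naor, Peres, Schramm and Sheffield \cite{NPSS} established Markov type $2$ for $2$-uniformly smooth Banach spaces.
Ohta \cite{Oh} established it for Alexandrov spaces of nonnegative curvature, with a constant independent of the dimension
(see \cite{ANN} and \cite{Zo} for later work on that constant).
His theorem gives dimension-free extension from these spaces into $2$-uniformly convex Banach spaces.
For Hilbert targets there is no loss at all, by the theorem of Lang and Schroeder \cite{LS}.

These proofs rest on triangle comparison, which is not available under a Ricci curvature bound.
The estimates known to us for $N$-manifolds of nonnegative Ricci curvature use only the doubling property.
Lee and Naor \cite{LN} obtain extension into any Banach space with loss $O(N)$,
and Ding, Lee and Peres \cite{DLP} obtain Markov type $2$ with constant $O(N)$.
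The latter proof embeds the space into a Hilbert space one scale at a time.
Embeddings alone cannot be expected to give less than $\sqrt{N}$,
since there are flat $N$-tori whose Euclidean distortion has at least this order \cite{KN}.

Our main result is that the true order is $N^{1/4}$.
Every $\RCD(0,N)$ space has Markov type $2$ with constant at most $CN^{1/4}$ (Theorem \ref{th:main}).
Hence Lipschitz maps from its subsets into a $2$-uniformly convex Banach space extend with loss $O(N^{1/4})$
(Corollary \ref{cr:Lip}).
In the other direction, for every $N \ge 2$ there is a closed $N$-manifold of positive Ricci curvature
whose Markov type constant is at least $cN^{1/4}$ (Theorem \ref{th:low}).
For large $N$ there are also such manifolds on which Kirszbraun's theorem fails by a factor $N^{1/4-\ve}$ (Theorem \ref{th:ext}).
Thus neither Ohta's theorem nor that of Lang and Schroeder has a dimension-free analogue for Ricci curvature,
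and in both cases the failure is governed by the same exponent.

The exponent comes from a balance of two errors.
Running the heat flow for time $r^2$ changes distances by $O(\sqrt{N}r)$.
The smoothed metric is controlled at scale $r$ by a Hilbertian one, with constants independent of $N$.
A reversible chain with unit steps therefore makes about $l/r^2$ moves of size $r$ in time $l$.
It travels a distance $O(\sqrt{N}r+l/r)$, and the best choice of $r$ gives $N^{1/4}\sqrt{l}$.
For the lower bounds we reproduce lamplighter graphs, up to scale $\sqrt{N}$, inside $N$-manifolds of positive Ricci curvature.

Sections \ref{sc:Mark} and \ref{sc:Ric} collect what we need on Markov type and on Ricci curvature.
The upper bounds are proved in Section \ref{sc:thm}.
We construct the manifolds in Section \ref{sc:lamp} and deduce the lower bounds in Section \ref{sc:low}.
Section \ref{sc:rem} contains some further remarks.

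\section{Markov type}\label{sc:Mark}

A Markov chain $\{Z_k\}_{k \ge 0}$ on a finite set $I$, with transition matrix $A=(a_{ij})$ and initial law $(\pi_i)$,
is stationary and reversible if $\pi_i a_{ij}=\pi_j a_{ji}$ for all $i,j \in I$.
In this case $(Z_0,\ldots,Z_l)$ and $(Z_l,\ldots,Z_0)$ have the same law.

\begin{definition}[Markov type, \cite{Ba}]
A metric space $(X,d)$ has {\it Markov type $2$} if there is $K \ge 1$ such that
\begin{equation}\label{eq:M2}
\E\big[ d(x_{Z_0},x_{Z_l})^2 \big] \le K^2 l\, \E\big[ d(x_{Z_0},x_{Z_1})^2 \big]
\end{equation}
for all such chains, all $\{x_i\}_{i \in I} \subset X$ and all $l \ge 1$.
We write $M_2(X)$ for the least such $K$.
\end{definition}

Ball's definition by resolvents, which is the one used in \cite{Oh}, gives a constant between
$M_2(X)/(2\sqrt{e})$ and $M_2(X)$ (\cite[Theorem 1.6]{Ba}).

A Banach space $Y$ is {\it $2$-uniformly convex} if, for some $K \ge 1$ and all $v,w \in Y$,
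\[ \Big\| \frac{v+w}{2} \Big\|^2 +\frac{1}{4K^2}\|v-w\|^2 \le \frac{\|v\|^2+\|w\|^2}{2}. \]
The least such $K$ is denoted by $C_2(Y)$.
It equals $1$ for Hilbert spaces and $1/\sqrt{p-1}$ for $L^p$, $1<p \le 2$.

\begin{theorem}[{\cite[Theorems 1.7 and 4.1]{Ba}}]\label{th:Ball}
Suppose that $X$ has Markov type $2$ and that $Y$ is $2$-uniformly convex.
Every Lipschitz map $f$ from a subset of $X$ into $Y$ has an extension $\tilde f:X \lra Y$ with
$\Lip(\tilde f) \le 6M_2(X)C_2(Y)\Lip(f)$.
\end{theorem}

We will also use Burkholder's inequality \cite{Bu}.
If $\xi_1,\ldots,\xi_l$ are martingale differences with values in a Hilbert space, then
\begin{equation}\label{eq:Bu}
3^{-4}\, \E\Big[ \Big( \sum_k \|\xi_k\|^2 \Big)^2 \Big] \le \E\Big[ \Big\| \sum_k \xi_k \Big\|^4 \Big]
\le 3^4\, \E\Big[ \Big( \sum_k \|\xi_k\|^2 \Big)^2 \Big].
\end{equation}

\section{Spaces of nonnegative Ricci curvature}\label{sc:Ric}

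We refer to \cite{AGS1} and \cite{EKS} for $\RCD(0,N)$ spaces $(X,d,\fm)$, $1 \le N<\infty$,
and assume that $\fm$ has full support.

\begin{example}
Complete connected Riemannian $N$-manifolds with $\Ric \ge 0$ are $\RCD(0,N)$ spaces.
So are their pointed measured Gromov--Hausdorff limits, collapsed or not,
and $N$-dimensional Alexandrov spaces of nonnegative curvature.
\end{example}

Let $p_t(x,\cdot)\fm$ be the heat kernel of $\partial_t=\Delta$, which is a probability measure,
and put $P_tf(x)=\int f\,p_t(x,\cdot)\,d\fm$.
The upper bounds use only the following standard facts.

\begin{theorem}[\cite{AGS1}, \cite{AGS2}, \cite{EKS}]\label{th:heat}
In an $\RCD(0,N)$ space, for all $x,y \in X$, $t>0$ and bounded $1$-Lipschitz functions $f$, we have
\begin{align}
|P_tf(x)-P_tf(y)| &\le d(x,y), \label{eq:H1}\\
P_t(f^2)(x)-P_tf(x)^2 &\le 2t, \label{eq:H2}\\
\int_X \Big( \sqrt{p_t(x,z)}-\sqrt{p_t(y,z)} \Big)^2 \,d\fm(z) &\le \frac{d(x,y)^2}{4t}, \label{eq:H3}\\
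\int_X d(x,z)^2 p_t(x,z) \,d\fm(z) &\le 2Nt. \label{eq:H4}
\end{align}
\end{theorem}

The first two are the gradient estimate and the local Poincar\'e inequality.
The log-Harnack inequality bounds the relative entropy of the two heat kernels by $d(x,y)^2/4t$,
and the relative entropy dominates the left-hand side of \eqref{eq:H3}.
Finally, \eqref{eq:H4} is a special case of the space-time Wasserstein contraction in \cite{EKS}.
For manifolds all four are classical (see \cite{BGL}).

The examples will be constructed by means of the $\Gamma$-calculus.
For second order differential operators $L,L'$ without terms of order zero, put
\begin{gather*}
\Gamma_L(u,v):=\tfrac12 \{ L(uv)-uLv-vLu \}, \qquad \Gamma_L(u):=\Gamma_L(u,u),\\
\Gamma_2^{L,L'}(u):=\tfrac12 L\Gamma_{L'}(u)-\Gamma_{L'}(u,Lu).
\end{gather*}
The last expression is additive in $L$ and in $L'$.
Suppose that $L$ is elliptic on a closed connected manifold $W$ and symmetric with respect to a smooth positive measure.
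Then $\Gamma_L$ is dual to a Riemannian metric $h$.
We say that $L$ satisfies $\CD(\lambda,N)$ if
\[ \Gamma_2^{L,L}(u) \ge \lambda\Gamma_L(u)+\frac{(Lu)^2}{N} \qquad \text{for all } u \in C^\infty(W). \]
The next lemma is well known (cf.\ \cite{Lo}).

\begin{lemma}\label{lm:warp}
Let $L$ satisfy $\CD(\lambda,N)$, where $\lambda>0$ and $N \ge \dim W+2$ is an integer.
Then $(W,h)$ admits a distance preserving embedding into a closed $N$-manifold with $\Ric>0$.
\end{lemma}

\begin{proof}
Put $p=N-\dim W$ and write the symmetrizing measure as $\varphi^p \mathrm{vol}_h$.
The condition $\CD(\lambda,N)$ means that $\Ric_h-p\varphi^{-1}\Hess\varphi \ge \lambda h$ (\cite[Appendix C]{BGL}).
The left-hand side is the horizontal Ricci curvature of the warped product $h+\ve^2\varphi^2 g_{S^p}$ on $W \times S^p$.
The mixed Ricci curvature vanishes, and the vertical one is $(p-1)(\ve\varphi)^{-2}+O(1)$, which is positive for small $\ve$.
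The slices $W \times \{\theta\}$ preserve distances because the projection onto $W$ is $1$-Lipschitz.
\end{proof}

\section{Markov type of $\RCD(0,N)$ spaces}\label{sc:thm}

In this section $(X,d,\fm)$ is an $\RCD(0,N)$ space, $\nu:=\sqrt{N}$, and $C$ denotes universal constants.
For $r>0$, define a pseudometric and a map into $L^2(\fm)$ by
\[ d_r(x,y):=\sup_f |P_{r^2}f(x)-P_{r^2}f(y)|, \qquad \Phi_r(x):=2r\sqrt{p_{r^2}(x,\cdot)}, \]
where $f$ runs over the bounded $1$-Lipschitz functions.
Thus $d_r$ is the $L^1$-Wasserstein distance between heat kernels (compare \cite{GM}).
We have $\|\Phi_r(x)\|=2r$, and $\Phi_r$ is $1$-Lipschitz by \eqref{eq:H3}.

\begin{lemma}\label{lm:dr}
We have $d_r \le d \le d_r+3\nu r$.
If $\|\Phi_r(x)-\Phi_r(y)\| \le r$, then $d_r(x,y) \le 2r$.
\end{lemma}

\begin{proof}
The first inequality is \eqref{eq:H1}.
By \eqref{eq:H4}, $|P_{r^2}f-f| \le \sqrt{2}\nu r$ for $1$-Lipschitz $f$.
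Applying this to $f=\min\{d(x,\cdot),d(x,y)\}$ gives the second inequality.

For the last assertion, let $p,p'$ be the heat kernels at $x,y$, so that $\|\sqrt{p}-\sqrt{p'}\| \le 1/2$.
Put $a=P_{r^2}f(x)$, $b=P_{r^2}f(y)$ and $g=f-(a+b)/2$.
The Cauchy--Schwarz inequality and \eqref{eq:H2} give
\[ |a-b|=\Big| \int g(p-p')\,d\fm \Big| \le \frac12\Big( \|g\sqrt{p}\|+\|g\sqrt{p'}\| \Big)
\le \sqrt{2r^2+\frac{(a-b)^2}{4}}. \]
Hence $(a-b)^2 \le 8r^2/3$.
\end{proof}

Now fix a stationary reversible chain $\{Z_k\}$, points $\{x_i\}_{i \in I} \subset X$ and $l \ge 1$.
Put
\begin{gather*}
\delta_k:=d(x_{Z_{k-1}},x_{Z_k}), \qquad v(i):=\sum_j a_{ij}d(x_i,x_j)^2,\\
Q:=\sum_{k=1}^l \delta_k^2+\sum_{k=0}^l v(Z_k).
\end{gather*}
Then $\E[Q]=(2l+1)\E[\delta_1^2]$, and $Q$ does not depend on $r$.

The proof of the next lemma uses the forward and backward martingales of Lyons and Zheng \cite{LZ},
which were brought to this subject in \cite{NPSS}.
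Their use with a different Hilbertian map at each scale is due to \cite{DLP}.
Here we count the jumps of these martingales, by L\'epingle's method \cite{Le}, instead of estimating their size.

\begin{lemma}\label{lm:tail}
For every $r>0$,
\[ \Pr\big( d(x_{Z_0},x_{Z_l})>36\nu r \big) \le C\, \E\bigg[ \min\Big\{ 1,\frac{Q}{\nu r^2} \Big\}^2 \bigg]. \]
\end{lemma}

\begin{proof}
Put $u(i):=\Phi_r(x_i)$.
Let $t_0=0$, and let $t_{j+1}$ be the first time $k \in (t_j,l]$ at which $\|u(Z_k)-u(Z_{t_j})\|>r$.
Suppose that $t_J$ is the last of these times.
By Lemma \ref{lm:dr}, the chain moves a $d_r$-distance at most $2r$ from time $t_j$ to time $t_{j+1}-1$,
and likewise from $t_J$ to $l$.
The step at time $k=t_{j+1}$ has length at most $\delta_k \le r+\delta_k^2/r$.
Therefore
\begin{equation}\label{eq:path}
d(x_{Z_0},x_{Z_l}) \le 3\nu r+2r+3rJ+\frac{Q}{r}.
\end{equation}

To estimate $J$, put
\[ \xi_k:=u(Z_k)-Au(Z_{k-1}), \qquad \xi'_k:=u(Z_{k-1})-Au(Z_k), \qquad w:=Au-u. \]
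The $\xi_k$ are martingale differences, and the $\xi'_k$ are the corresponding differences for the reversed chain.
We have $\|w(i)\|^2 \le v(i)$, and hence
\begin{equation}\label{eq:xi}
\|\xi_k\| \le 4r, \qquad \sum_{k=1}^l \|\xi_k\|^2 \le 2Q.
\end{equation}
For $s<t$, telescoping gives
\begin{equation}\label{eq:LZ}
2\{ u(Z_t)-u(Z_s) \}=\sum_{s<k \le t}\xi_k-\sum_{s<k \le t}\xi'_k-w(Z_t)+w(Z_s).
\end{equation}
Let $J_+$ be the largest number of disjoint intervals $(s,t] \subset (0,l]$ with $\|\sum_{s<k \le t}\xi_k\| \ge r/2$.
Define $J_-$ in the same way from the $\xi'_k$.
For $(s,t)=(t_j,t_{j+1})$, one of the four terms on the right of \eqref{eq:LZ} has norm at least $r/2$.
There are at most $4Q/r^2$ times $k$ with $\|w(Z_k)\| \ge r/2$, and each is an endpoint of at most two of these intervals.
Thus $J \le J_++J_-+8Q/r^2$, and \eqref{eq:path} becomes
\[ d(x_{Z_0},x_{Z_l}) \le 5\nu r+3r(J_++J_-)+\frac{25Q}{r}. \]
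The right-hand side is at most $36\nu r$ if $Q \le \nu r^2$ and $J_\pm \le \nu$.
The probability that $Q>\nu r^2$ obviously satisfies the required bound,
and $(J_-,Q)$ has the same law as $(J_+,Q)$ by reversibility.
It remains to estimate $\Pr(J_+>\nu,\ Q \le \nu r^2)$.

Let $\tau$ be the first $k \le l$ with $\sum_{i \le k}\|\xi_i\|^2>2\nu r^2$, and $\tau=l$ if there is none.
By \eqref{eq:xi}, $\tau=l$ whenever $Q \le \nu r^2$, and in all cases
\[ \sum_{k \le \tau}\|\xi_k\|^2 \le \min\{2Q,2\nu r^2+16r^2\} \le 18\min\{Q,\nu r^2\}. \]
Consider the martingale $S_k:=\sum_{i \le k \wedge \tau}\xi_i$.
Put $s_0=0$, and let $s_{j+1}$ be the first $k>s_j$ with $\|S_k-S_{s_j}\| \ge r/4$ (possibly $\infty$).
Let $G$ be the number of $j \ge 1$ with $s_j \le l$.
Every interval $(s,t]$ with $\|S_t-S_s\| \ge r/2$ contains some $s_j$, so $J_+ \le G$ when $Q \le \nu r^2$.
We apply \eqref{eq:Bu} first to the martingale $\{S_{s_j \wedge l}\}_j$ and then to $\{S_k\}_k$, and obtain
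\begin{align*}
\E\bigg[ \Big( \frac{r^2G}{16} \Big)^2 \bigg]
&\le \E\bigg[ \Big( \sum_j \|S_{s_{j+1} \wedge l}-S_{s_j \wedge l}\|^2 \Big)^2 \bigg]\\
&\le 3^4\,\E\big[ \|S_l\|^4 \big] \le C\,\E\big[ \min\{Q,\nu r^2\}^2 \big].
\end{align*}
Since $\Pr(G>\nu) \le \E[G^2]/\nu^2$, the lemma follows.
\end{proof}

\begin{theorem}\label{th:main}
There is a universal constant $C$ such that every $\RCD(0,N)$ space $X$ satisfies
\[ M_2(X) \le CN^{1/4}. \]
In particular, this holds for all complete connected Riemannian $N$-manifolds with $\Ric \ge 0$.
\end{theorem}

\begin{proof}
We integrate Lemma \ref{lm:tail} in $r$ and substitute $s=\nu r^2$:
\begin{align*}
\E\big[ d(x_{Z_0},x_{Z_l})^2 \big]
&=(36\nu)^2 \int_0^\infty 2r\Pr\big( d(x_{Z_0},x_{Z_l})>36\nu r \big) \,dr\\
&\le C\nu\, \E\bigg[ \int_0^\infty \min\Big\{ 1,\frac{Q}{s} \Big\}^2 ds \bigg] =2C\nu\,\E[Q].
\end{align*}
As $\E[Q] \le 3l\,\E[\delta_1^2]$, this is \eqref{eq:M2} with $K^2=6C\sqrt{N}$.
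\end{proof}

Theorem \ref{th:Ball} now gives the following.

\begin{corollary}\label{cr:Lip}
Let $X$ be an $\RCD(0,N)$ space and $Y$ a $2$-uniformly convex Banach space.
Every Lipschitz map $f$ from a subset of $X$ into $Y$ has an extension $\tilde f:X \lra Y$ with
\[ \Lip(\tilde f) \le CN^{1/4}C_2(Y)\Lip(f). \]
\end{corollary}

\section{Lamplighter graphs in positive Ricci curvature}\label{sc:lamp}

Let $D,n,q \ge 2$ be integers, and put $\Lambda:=\{0,\ldots,n-1\}^D$ and $m:=n^D$.
The {\it lamplighter graph} has vertex set $\Lambda \times (\Z/q\Z)^\Lambda$.
An edge at $(x,v)$ either moves $x$ to a nearest neighbour in $\Lambda$ or changes the coordinate $v_x$ by $\pm1$.
We write $\|v\|:=\sum_{z \in \Lambda}\mathrm{dist}(v_z,q\Z)$.

\begin{proposition}\label{pr:lamp}
For each $D$ there is a constant $C=C(D)$ with the following property.
For all $n,q \ge 2$ and every integer $N \ge Cm\log^2(mq)$, there are a closed $N$-manifold $M$ with $\Ric>0$
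and a map $\iota$ from the vertices of the lamplighter graph into $M$ such that
\begin{itemize}
\item[{\rm (i)}] adjacent vertices are mapped to points at distance at most $C$;
\item[{\rm (ii)}] $d\big( \iota(x,v),\iota(x',v') \big) \ge C^{-1}\min\{ \sqrt{N},\|v-v'\| \}$ for all pairs of vertices.
\end{itemize}
\end{proposition}

Each lamp will be a large $2$-sphere, which can be rotated cheaply only by the holonomy of a flat connection over its own cell.
Flatness keeps the negative Ricci curvature bounded, however large the lamps are.
We then compensate for it by a sphere of high dimension, in the spirit of Wei's examples \cite{We}.
Throughout this section, constants depend only on $D$.

\subsection*{The fibre}

Let $\Sigma=\R^D \cup \{\infty\}$ carry the round metric $(1+|x|^2/n^2)^{-2}dx^2$, and let
\[ F:=\Sigma \times \prod_{z \in \Lambda}S^2_z \]
be its Riemannian product with $m$ unit spheres.
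Its metric $g$ satisfies $\Ric \ge n^{-2}g$.
Denote by $T_z$ the Killing field that rotates $S^2_z$ about a fixed axis with period $2\pi$.

Fix a smooth function $\theta:\R \lra \R$ that equals $0$ on $(-\infty,1/3]$ and $1$ on $[2/3,\infty)$.
Fix $\zeta \in C_c^\infty((0,1)^D)$ equal to $1$ on $[1/3,2/3]^D$, and put
\[ \psi(x):=1+\zeta(x)\big( e^{2\pi \sqrt{-1}\,\theta(x_1)}-1 \big), \qquad \psi_z(x):=\psi(x-z). \]
Thus $\psi=1$ outside a compact subset of the open unit cube.
Along the main diagonal of the cube, $\psi$ runs once around the unit circle.
Let $\eta \in C_c^\infty((-1,n+1)^D)$ equal $1$ on $[0,n]^D$, with derivatives of each order bounded independently of $n$.
We define $\chi:=\eta\prod_z|\psi_z|^2$ and smooth vector fields on $F$ by
\[ V_i:=\chi\,\partial_i+\frac1q\sum_{z \in \Lambda}\mathrm{Im}\big( \overline{\psi_z}\,\partial_i\psi_z \big)T_z,
\qquad i=1,\ldots,D. \]
Where $\chi \ne 0$ we have $V_i=\chi Y_i$, with $Y_i=\partial_i+q^{-1}\sum_z \partial_i(\arg\psi_z)T_z$, and the $Y_i$ commute.
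Where $\chi=0$, all the $V_i$ vanish.
Hence everywhere
\begin{equation}\label{eq:inv}
[V_i,V_j]=(\partial_i\chi)V_j-(\partial_j\chi)V_i.
\end{equation}
Put $b_i:=\mathrm{div}\,V_i$ and
\[ H:=\sum_i (V_i^2+b_iV_i). \]
This operator is symmetric with respect to the volume of $F$, and $\Gamma_H(u)=\sum_i(V_iu)^2$.

\begin{lemma}\label{lm:fib}
There is $B=B(D) \ge 1$ such that, for all $u \in C^\infty(F)$,
\begin{align}
\Gamma_H(u) &\le B|\nabla u|^2, \label{eq:F1}\\
\Gamma_2^{H,H}(u) &\ge B^{-1}(Hu)^2-B\Gamma_H(u), \label{eq:F2}\\
\Gamma_2^{\Delta,H}(u)+\Gamma_2^{H,\Delta}(u) &\ge -B|\Hess u|\sqrt{\Gamma_H(u)}-B|\nabla u|^2. \label{eq:F3}
\end{align}
\end{lemma}

\begin{proof}
Near any point, the $V_i$ involve only $\Sigma$ and at most one factor $S^2_z$.
Their coefficients, and the metric of $\Sigma$ on $[-1,n+1]^D$ and its inverse,
have derivatives of each order bounded independently of $n$ and $q$.
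This gives \eqref{eq:F1}, and it is the meaning of ``bounded'' below.

We have
\[ \Gamma_2^{H,H}(u)=\sum_{i,j}\Big\{ (V_iV_ju)^2+V_ju \cdot [V_i^2+b_iV_i,V_j]u \Big\}. \]
By \eqref{eq:inv}, each commutator is a linear combination of the operators $V_aV_b$ and $V_a$ with bounded coefficients.
So the right-hand side is at least $\frac12\sum_{i,j}(V_iV_ju)^2-C\Gamma_H(u)$.
Since $(Hu)^2 \le 2D\sum_i(V_i^2u)^2+C\Gamma_H(u)$, we obtain \eqref{eq:F2}.

Next,
\[ \Gamma_2^{\Delta,H}(u)=\sum_i\Big\{ |\nabla V_iu|^2+V_iu \cdot [\Delta,V_i]u \Big\}. \]
The Laplacians of the factors not involved in $V_i$ commute with $V_i$.
Hence $|[\Delta,V_i]u| \le C(|\Hess u|+|\nabla u|)$, with $C$ independent of $m$.
Finally, let $S_i:=\mathcal{L}_{V_i}g^{-1}$ be the Lie derivative of the dual metric.
Applying twice the identity
\[ V_i\langle \nabla u,\nabla u' \rangle
=S_i(du,du')+\langle \nabla V_iu,\nabla u' \rangle+\langle \nabla u,\nabla V_iu' \rangle, \]
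we find
\begin{align*}
\Gamma_2^{H,\Delta}(u)=\sum_i\Big\{ &|\nabla V_iu|^2+2S_i(dV_iu,du)\\
&+\tfrac12(\mathcal{L}_{V_i}S_i+b_iS_i)(du,du)-V_iu\,\langle \nabla b_i,\nabla u \rangle \Big\}.
\end{align*}
The tensors $S_i$, $\mathcal{L}_{V_i}S_i$, $b_i$ and $\nabla b_i$ are bounded.
The first term absorbs the second up to $C|\nabla u|^2$, so $\Gamma_2^{H,\Delta}(u) \ge -C|\nabla u|^2$.
Together with \eqref{eq:F1}, these estimates give \eqref{eq:F3}.
\end{proof}

\subsection*{The total space}

Put $B':=e^2(B^2+B)$, $\kappa:=4(B'+1)$ and $\sigma:=C_1\log(mq)$.
Since $m \ge n^2$, we can choose $C_1=C_1(D)$ so large that
\begin{equation}\label{eq:sig}
\sigma \ge 1, \qquad e^{\sigma/4} \ge q\sqrt{m}, \qquad \frac{e^{\sigma/2}}{n^2(1+e^2B)} \ge \kappa\sigma+B'+1.
\end{equation}
Let $m':=\dim F=D+2m$ and $k:=\lfloor N/2 \rfloor$.
If the constant in Proposition \ref{pr:lamp} is large enough, then
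\begin{equation}\label{eq:k}
k \ge 4m'\sigma^2+2B+2.
\end{equation}

Let $S$ be the round $k$-sphere of radius $\rho:=\sqrt{k/\kappa}$.
Fix a point $o \in S$ and put $y:=\cos(d(o,\cdot)/\rho)$.
Then $\Delta_Sy=-\kappa y$ and $|\nabla_Sy| \le 1/\rho$.
On $W:=S \times F$ we consider the operator
\[ L:=\Delta_S+\alpha\Delta_F+\beta H, \qquad \alpha:=e^{\sigma(1-2y)}, \quad \beta:=e^{-2y}. \]
It is elliptic and symmetric with respect to the product of the two volume measures.
We have $\Gamma_L(u)=|\nabla_Su|^2+\Theta$, where
\[ \Theta:=\alpha|\nabla_Fu|^2+\beta\Gamma_H(u). \]

\begin{lemma}\label{lm:CD}
The operator $L$ satisfies $\CD(\lambda,N)$ with $\lambda=\min\{1,\rho^{-2}\}$.
\end{lemma}

\begin{proof}
We expand $\Gamma_2^{L,L}(u)$ by additivity.
Bochner's formula on $S$ gives
\begin{equation}\label{eq:SS}
\Gamma_2^{\Delta_S,\Delta_S}(u) \ge \frac{(\Delta_Su)^2}{k}+\frac{k-1}{\rho^2}|\nabla_Su|^2.
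\end{equation}
The functions $\alpha$ and $\beta$ are constant along $F$, and $\beta \le e^2$.
We use Bochner's formula on $F$, Lemma \ref{lm:fib} and the inequality
\[ \alpha\beta B|\Hess_Fu|\sqrt{\Gamma_H(u)} \le \tfrac12\alpha^2|\Hess_Fu|^2+\tfrac12B^2\beta^2\Gamma_H(u). \]
They show that the terms involving only $\alpha\Delta_F$ and $\beta H$ add up to at least
\begin{equation}\label{eq:FF}
\frac{(\alpha\Delta_Fu)^2}{2m'}+\frac{(\beta Hu)^2}{B}+\frac{\alpha^2}{n^2}|\nabla_Fu|^2-B'\Theta.
\end{equation}

For the mixed terms, let $(c,P)$ be $(\alpha,\Delta_F)$ or $(\beta,H)$, and let $\{e_j\}$ be a local orthonormal frame of $S$.
The $e_j$ commute with $P$, so
\begin{align*}
\Gamma_2^{\Delta_S,cP}(u)
&=\tfrac12(\Delta_Sc)\Gamma_P(u)+\sum_j\big\{ 2(e_jc)\Gamma_P(u,e_ju)+c\,\Gamma_P(e_ju) \big\},\\
\Gamma_2^{cP,\Delta_S}(u)
&=\sum_j c\,\Gamma_P(e_ju)-\langle \nabla_Su,\nabla_Sc \rangle Pu.
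\end{align*}
Completing the square, we see that their sum is at least
\begin{equation}\label{eq:SF}
\tfrac12(\Delta_S\log c)\,c\,\Gamma_P(u)-\langle \nabla_Su,\nabla_S\log c \rangle\, cPu.
\end{equation}
Here $\frac12\Delta_S\log\alpha=\kappa\sigma y$ and $\frac12\Delta_S\log\beta=\kappa y$.
The last term of \eqref{eq:SF} is bounded in absolute value, in the two cases, by
\[ \frac{(\alpha\Delta_Fu)^2}{4m'}+\frac{4m'\sigma^2}{\rho^2}|\nabla_Su|^2
\qquad \text{and} \qquad \frac{(\beta Hu)^2}{2B}+\frac{2B}{\rho^2}|\nabla_Su|^2. \]
Adding \eqref{eq:SS}, \eqref{eq:FF} and \eqref{eq:SF}, and using \eqref{eq:k}, we obtain
\[ \Gamma_2^{L,L}(u) \ge \frac{(\Delta_Su)^2}{k}+\frac{(\alpha\Delta_Fu)^2}{4m'}+\frac{(\beta Hu)^2}{2B}
+\frac{|\nabla_Su|^2}{\rho^2}+\mathcal{R}, \]
where
\[ \mathcal{R}:=\frac{\alpha^2}{n^2}|\nabla_Fu|^2+\kappa y\big( \sigma\alpha|\nabla_Fu|^2+\beta\Gamma_H(u) \big)-B'\Theta. \]
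By the Cauchy--Schwarz inequality, the first three terms add up to at least $(Lu)^2/(k+4m'+2B) \ge (Lu)^2/N$.

It remains to show that $\mathcal{R} \ge \Theta$.
If $y \ge 1/4$, then $\mathcal{R} \ge (\kappa/4-B')\Theta=\Theta$.
If $y \le 1/4$, then $\alpha \ge e^{\sigma/2} \ge 1$, and \eqref{eq:F1} gives $\Theta \le (1+e^2B)\alpha|\nabla_Fu|^2$.
In this case \eqref{eq:sig} yields
\[ \mathcal{R} \ge \bigg( \frac{e^{\sigma/2}}{n^2(1+e^2B)}-\kappa\sigma-B' \bigg)\Theta \ge \Theta. \qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:lamp}]
We have $N \ge \dim W+2$ by \eqref{eq:k}.
In view of Lemmas \ref{lm:warp} and \ref{lm:CD}, it suffices to construct $\iota$ with values in $(W,h)$,
where $h$ is dual to $\Gamma_L$.
The norm of a tangent vector $(\xi_S,\xi_F)$ is given by
\begin{equation}\label{eq:h}
|(\xi_S,\xi_F)|_h^2=|\xi_S|^2+\min\bigg\{ \frac{|\xi|_g^2}{\alpha}+\frac{\sum_ia_i^2}{\beta} \;:\; \xi_F=\xi+\sum_ia_iV_i \bigg\}.
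\end{equation}
Identify the equator of each $S^2_z$ with $\R/2\pi\Z$, and put
\[ \iota(x,v):=\big( o,\ x,\ (2\pi v_z/q)_{z \in \Lambda} \big). \]

Over $o$ we have $\beta=e^{-2}$, so $|\sum_ia_iV_i|_h \le e|a|$.
Along the edges of the grid in $[0,n]^D$ we have $V_i=\partial_i$.
Hence moving $x$ to a neighbour costs at most $e$.
The flow of $\sum_iV_i$ for time $1$ takes $x \in \Lambda$ to $x+(1,\ldots,1)$ along the diagonal of its cell.
It rotates $S^2_x$ by $2\pi/q$ and fixes the other lamps.
Returning along the edges of the cell, we change $v_x$ by $1$ at a total cost of at most $e(\sqrt{D}+D)$.
This proves (i).

For (ii), take a unit speed path of length $\ell<\rho/2$ from $\iota(x,v)$ to $\iota(x',v')$.
Along it $y \ge \cos(1/2)>3/4$, so $\alpha \le e^{-\sigma/2}$ and $\beta \le 1$.
By \eqref{eq:h}, its $F$-velocity has the form $\xi+\sum_ia_iV_i$ with $|\xi|_g \le e^{-\sigma/4}$ and $|a| \le 1$.
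At each point the $V_i$ move at most one lamp, with speed at most $C/q$.
By \eqref{eq:sig}, the sum of the speeds of all the lamps is therefore at most
\[ \sqrt{m}\,e^{-\sigma/4}+\frac{C}{q} \le \frac{C+1}{q}. \]
The lamps must travel a total distance of at least $2\pi\|v-v'\|/q$.
Thus $\ell \ge 2\pi\|v-v'\|/(C+1)$.
Since $\rho$ is comparable to $\sqrt{N}$, we obtain (ii).
\end{proof}

\section{Optimality of the exponent}\label{sc:low}

The first lower bound uses the linear speed of the lamplighter walk over $\Z^3$,
a phenomenon that goes back to \cite{KV}.

\begin{theorem}\label{th:low}
There is $c>0$ such that, for every $N \ge 2$, some closed $N$-manifold $M$ with $\Ric>0$ satisfies $M_2(M) \ge cN^{1/4}$.
\end{theorem}

\begin{proof}
As $M_2 \ge 1$ always, we may assume that $N$ is large.
Take $D=3$, $q=2$, $n=\lfloor N^{1/4}/2 \rfloor$ and $l=n^2$.
Then $m \le N^{3/4}$, so Proposition \ref{pr:lamp} applies.

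On $\{0,\ldots,n-1\}$, consider the walk that moves to each neighbour with probability $1/4$ and otherwise stays.
Its eigenvalues are $\cos^2(\pi j/2n)$, $0 \le j<n$.
Started from the uniform law, it is at its starting point at time $t \in [1,n^2]$ with probability
\[ \frac1n\sum_{j=0}^{n-1}\cos^{2t}\frac{\pi j}{2n} \le \frac1n+\int_0^\infty e^{-\pi^2ts^2/4}\,ds \le \frac{2}{\sqrt{t}}. \]
Let $\{x(t)\}$ be the product of three independent such walks.
The expected number of pairs $(s,t) \in \{0,\ldots,l\}^2$ with $x(s)=x(t)$ is at most
\[ (l+1)\Big( 1+16\sum_{t \ge 1}t^{-3/2} \Big) \le 43(l+1). \]
By the Cauchy--Schwarz and Jensen inequalities, the expected number of sites visited up to time $l$ is at least $(l+1)/43$.

Define a chain $Z_t=(x(t),v(t))$ on the lamplighter graph, started from the uniform law.
In each step we resample the lamp at the current site uniformly, move $x$ as above, and resample the lamp at the new site.
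The transition matrix is symmetric, and each step traverses at most five edges.
At time $l$, each visited lamp differs from its initial value with probability $1/2$.
Hence $\E\|v(l)-v(0)\| \ge l/86$, while always $\|v(l)-v(0)\| \le l+1 \le \sqrt{N}$.
Proposition \ref{pr:lamp} now gives
\[ \E\big[ d(\iota Z_0,\iota Z_l)^2 \big] \ge c\,l^2, \qquad \E\big[ d(\iota Z_0,\iota Z_1)^2 \big] \le C. \]
Therefore $M_2(M)^2 \ge c\,l/C$, and $l$ is comparable to $\sqrt{N}$.
\end{proof}

A large Markov type constant does not by itself obstruct extension.
To show that Corollary \ref{cr:Lip} is sharp, we combine rescaled copies of our manifolds by random rounding.
This turns an extension into a Lipschitz map defined on $\ell_1^m$,
to which we apply the linearization argument of Johnson and Lindenstrauss \cite{JL}.
We need Kashin's theorem \cite{Ka}: there is a subspace $E \subset \R^m$ with $\dim E \ge m/2$ such that,
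for a universal constant $C$,
\begin{equation}\label{eq:Ka}
\sqrt{m}\,|x| \le C\|x\|_1 \qquad \text{for all } x \in E,
\end{equation}
where $|\cdot|$ is the Euclidean norm.

\begin{theorem}\label{th:ext}
For every $\ve>0$ and all sufficiently large $N$, there are a closed $N$-manifold $X$ with $\Ric>0$,
a finite set $Z \subset X$ and a nonconstant map $f$ from $Z$ into a Euclidean space $E$,
such that every extension $\tilde f:X \lra E$ satisfies
\[ \Lip(\tilde f) \ge N^{1/4-\ve}\Lip(f). \]
\end{theorem}

\begin{proof}
Fix an integer $D \ge 2$ with $D>1/\ve$.
Constants will depend only on $D$.
Let $n$ be large, $m=n^D$, $q=20m$ and $J=\lceil 2\log_2m \rceil$.
Proposition \ref{pr:lamp} provides a manifold $M$ of dimension $4m^2$.
Identify $\R^\Lambda$ with $\R^m$, and put $\omega(v):=\iota(0,v \bmod q)$ for $v \in \Z^m$.
To change one lamp we may walk to it and back.
Therefore
\begin{align}
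d\big( \omega(v),\omega(v') \big) &\le Cn\|v-v'\|_1 &&\text{for all } v,v' \in \Z^m, \label{eq:up}\\
d\big( \omega(v),\omega(v') \big) &\ge m/C &&\text{if } 2m \le \|v-v'\|_1 \le 10m. \label{eq:dn}
\end{align}

Let $X_0:=\prod_{j=0}^J 2^jM$ be the Riemannian product of the copies of $M$ with distances multiplied by $2^j$.
For $x \in \R^m$ and $s \in [0,1)$, put
\[ v^j_s(x):=\big( \lfloor 2^{-j}x_i+s \rfloor \big)_{i=1}^m, \qquad
\Psi_s(x):=\big( \omega(v^j_s(x)) \big)_{j=0}^J \in X_0. \]
Since $\int_0^1|\lfloor a+s \rfloor-\lfloor b+s \rfloor|\,ds=|a-b|$, it follows from \eqref{eq:up} that
\begin{equation}\label{eq:Psi1}
\int_0^1 d\big( \Psi_s(x),\Psi_s(x') \big) \,ds \le CnJ\|x-x'\|_1.
\end{equation}
Let $\Omega:=\{x \in E : \|x\|_1 \le 2^Jm\}$.
We claim that, for all $x,x' \in \Omega$ and all $s,s' \in [0,1)$,
\begin{equation}\label{eq:Psi2}
\|x-x'\|_1 \le C\,d\big( \Psi_s(x),\Psi_{s'}(x') \big)+4m.
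\end{equation}
Indeed, if $\|x-x'\|_1 \ge 4m$, choose $j \in \{0,\ldots,J\}$ with $4m \le 2^{-j}\|x-x'\|_1<8m$.
Rounding changes each coordinate by at most $1$, so $2m \le \|v^j_s(x)-v^j_{s'}(x')\|_1 \le 10m$.
By \eqref{eq:dn}, the distance in the $j$-th factor is at least $2^jm/C$, and \eqref{eq:Psi2} follows.

Let $Z$ be a maximal $m$-separated subset of the finite set $\{\Psi_s(x) : x \in \Omega,\ s \in [0,1)\}$.
For each $z \in Z$ choose $x(z) \in \Omega$ with $z=\Psi_s(x(z))$ for some $s$, and define
\[ f(z):=\sqrt{m}\,x(z) \in E. \]
By \eqref{eq:Ka} and \eqref{eq:Psi2}, $f$ is nonconstant and $\Lip(f) \le C$.

Let $\tilde f:X_0 \lra E$ be a $K$-Lipschitz extension, and suppose that $K \le \sqrt{m}$.
Put
\[ G_0(x):=\int_0^1 \tilde f\big( \Psi_s(x) \big) \,ds, \qquad x \in \R^m. \]
By \eqref{eq:Psi1}, $G_0$ is Lipschitz from $\ell_1^m$ to $E$ with constant $K':=CnJK$, and $K' \le m^{3/2}$ for large $n$.
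If $x \in \Omega$, then each $\Psi_s(x)$ lies within distance $m$ of some $z \in Z$.
For this $z$ we have $|f(z)-\sqrt{m}\,x| \le Cm$, by \eqref{eq:Ka} and \eqref{eq:Psi2}.
Thus $|G_0(x)-\sqrt{m}\,x| \le Km+Cm$.
Convolving $G_0$ with a smooth probability density supported in the unit ball of $\ell_1^m$,
we obtain a smooth map $G:\R^m \lra E$ such that
\begin{equation}\label{eq:G}
|\partial_iG| \le K' \quad (1 \le i \le m), \qquad |G(x)-\sqrt{m}\,x| \le Cm^{3/2} \quad (x \in \Omega).
\end{equation}

Let $\{w_a\}$ be an orthonormal basis of $E$.
The cube $\{\sum_at_aw_a : |t_a| \le 2^J\}$ is contained in $\Omega$.
Let $T:\R^m \lra E$ be the average of the differential of $G$ over this cube.
Integrating in $t_a$ and using \eqref{eq:G}, we get
\[ |Tw_a-\sqrt{m}\,w_a| \le Cm^{3/2}2^{-J} \le \frac{\sqrt{m}}{2} \]
for large $n$.
The images of the standard basis vectors under $T$ have norm at most $K'$.
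Comparing Hilbert--Schmidt norms gives
\[ \frac{m}{2} \cdot \frac{m}{4} \le \sum_a|Tw_a|^2 \le \|T\|_{\mathrm{HS}}^2 \le mK'^2. \]
Hence $K \ge c\,m^{1/2-1/D}/\log m$, and this also holds if $K>\sqrt{m}$.

Finally, $\dim X_0=4(J+1)m^2$.
Given a large $N$, take the largest $n$ for which $\dim X_0 \le N-2$, so that $m \ge c\sqrt{N/\log N}$.
Let $X$ be the product of $X_0$ with a round sphere of dimension $N-\dim X_0$, and place $Z$ in a slice.
Then $\Ric>0$ on $X$, and every extension of $f$ satisfies
\[ \frac{\Lip(\tilde f)}{\Lip(f)} \ge \frac{c\,N^{1/4-1/(2D)}}{\log^2N} \ge N^{1/4-\ve}. \qedhere \]
\end{proof}

\section{Additional remarks}\label{sc:rem}

Markov type is a bi-Lipschitz invariant, and Ohta's theorem bounds it universally in nonnegative Alexandrov curvature.
Theorem \ref{th:low} therefore separates the two curvature conditions quantitatively,
even if the dimension of the target is unrestricted.

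\begin{corollary}
For every $N \ge 2$ there is a closed $N$-manifold with $\Ric>0$ whose bi-Lipschitz embeddings into
Alexandrov spaces of nonnegative curvature all have distortion at least $cN^{1/4}$.
\end{corollary}

The proof of Theorem \ref{th:main} uses neither the semigroup property nor geodesics.
It applies to any metric space with a family of probability kernels satisfying \eqref{eq:H1}--\eqref{eq:H4}.
The dimension enters only through \eqref{eq:H4}.

Theorems \ref{th:main} and \ref{th:low} determine the largest Markov type constant up to a universal factor.
For the extension problem we have determined the exponent only,
and we do not know whether the factor $N^{-\ve}$ in Theorem \ref{th:ext} can be removed.
Our argument also does not decide whether the $2$-uniformly smooth geodesic spaces considered in \cite[Section 5]{Oh}
have Markov type $2$.

\end{document}
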